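# A localization transition for the translation-invariant polaron

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a quantum particle linearly coupled to a Bose field can localize itself, with no external potential. The condition is an integral test on the soft modes of the field. For regularly varying spectra it is necessary and sufficient for localization at strong coupling. Under a second infrared condition we prove delocalization and diffusion at weak coupling. The two conditions overlap, which establishes the polaron roughening transition discussed by Spohn in 1986. For example, Brownian motion in dimension $d\ge2$ with the bounded self-attraction $\alpha e^{-|x_t-x_s|^2}(1+|t-s|)^{-\xi}$, $1<\xi<2$, is diffusive for small $\alpha$ and has bounded mean square displacement for large $\alpha$, in the infinite-volume limit.

## 1. Introduction

### 1.1 The model

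A field mode is a pair $(k,\omega)\in M=\mathbb R^d\times(0,\infty)$. Let $\mu$ be a measure on $M$, invariant under $O(d)$ acting on $k$, with
$$\int(1+\omega^{-1})\,d\mu<\infty .$$
All sets of modes below are $O(d)$-invariant. For $S\subset M$, let $\mathcal F_S$ be the Fock space over $L^2(S,\mu)$, with vacuum $\Omega$. On $\mathcal F_S$ put
$$h_S(x)=d\Gamma(\omega)-\sqrt\alpha\,\big(a(e^{-ik\cdot x})+a^*(e^{-ik\cdot x})\big)+\alpha\int_S\frac{d\mu}{\omega}
=\int_S\omega\,\Big|a(k,\omega)-\frac{\sqrt\alpha\,e^{-ik\cdot x}}{\omega}\Big|^2d\mu\ \ge 0 .$$
The polaron Hamiltonian at coupling $\alpha>0$ is $H=-\frac12\Delta+h_M(x)$. The usual model with dispersion $\omega(k)$ and form factor $v(k)$ is the case where $\mu$ is the image of $|v(k)|^2dk$ under $k\mapsto(k,\omega(k))$.

Following Spohn [20], we add a harmonic trap and then remove it. Let
$$E(\kappa)=\inf\operatorname{spec}(H+\kappa|x|^2),\qquad \ell^2=\lim_{\kappa\downarrow0}\frac{E(\kappa)-E(0)}{\kappa}\in[0,\infty].$$
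Since $E$ is concave, $\ell^2$ is the limiting mean square radius of the trapped particle. We call the polaron **localized** if $\ell<\infty$. In that case every state with energy at most $E(\kappa)+\kappa$ has $\langle|x|^2\rangle\le\ell^2+1$. So the position distributions stay tight as $\kappa\downarrow0$, and translation symmetry is spontaneously broken.

Let $\mathbb W_z$ be Wiener measure started at $z$. The path measure of $H$ is
$$\mathbb P_T(dx)\propto\exp\Big(\alpha\iint_{0<s<t<T}W(x_t-x_s,t-s)\,ds\,dt\Big)\mathbb W_0(dx),\qquad W(x,t)=\int e^{ik\cdot x-\omega|t|}d\mu .$$
The potential $W$ is bounded. The infinite-volume mean square displacement is
$$\overline s(t)=\limsup_{T\to\infty}\frac1T\int_0^{T-t}\mathbb E_T|x_{u+t}-x_u|^2\,du,$$
and $\underline s(t)$ denotes the corresponding $\liminf$.

### 1.2 Previous results

Whether a polaron can trap itself is a question going back to Landau [14]. Spohn [20] identified localization with a roughening transition of the path measure, and observed that it requires long-range interaction in time.

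The results known for polaron Hamiltonians are negative. Spohn [20] and Fisher and Zwerger [7] gave conditions for delocalization at every coupling; see also [10]. Betz and Spohn [4] proved diffusivity for sufficiently fast decay of $W$. Lampart, Mitrouskas and Myśliwy [13] and Polzer [18] excluded a localized ground state for the Fröhlich model. Polzer [19] recently related the mean square displacement to the effective mass for a larger class. Phase transitions are known in the spin-boson model [2], where the symmetry is discrete.

The strongest positive results I know are those of Betz, Schmidt and Sellke [3], for $W=-f(x)/(1+|t|^\xi)$ with *unbounded* $f$. They bound $\mathbb E_T|x_T|^2$ uniformly in $T$ when $f(x)-\zeta|x|^\gamma$ is radial and quasi-convex for some $\zeta>0$, $0<\gamma\le2$, and $\xi<1+\gamma/2$. They leave open the case of bounded potentials, which is the case that arises from $H$. To my knowledge, localization has not been proved for any Hamiltonian of the above form.

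### 1.3 Results

Define the stiffness of a set of modes, and of the modes below frequency $\sigma$, by
$$\mathsf K[S]=\frac1d\int_S\frac{|k|^2}{\omega}\,d\mu,\qquad \mathsf K_R(\sigma)=\mathsf K\big[\{\omega\le\sigma,\ |k|\le R\}\big].$$
Let $\Sigma_j=\{2^{-j-1}<\omega\le2^{-j},\ |k|\le R\}$. We use the condition that, for some $c_0>0$,
$$\int_{\Sigma_j}\frac{1-\cos k\cdot x}{\omega}\,d\mu\ge c_0\,\mathsf K[\Sigma_j]\min(|x|^2,1)\qquad(j\ge0,\ x\in\mathbb R^d).\tag{N}$$
For $d\ge2$ and $R<\infty$ it holds automatically, because the spherical average of $1-\cos k\cdot x$ is at least $c\min(|k|^2|x|^2,1)$. For $d=1$ it excludes periodic potentials.

**Theorem 1 (localization).** Suppose that for some $R<\infty$
$$\int_0^1\frac{d\sigma}{\mathsf K_R(\sigma)}<\infty,\tag{L}$$
and that (N) holds if $d=1$. Then for all sufficiently large $\alpha$,
$$\ell^2\le C\alpha^{-1/2}\qquad\text{and}\qquad\sup_{t>0}\overline s(t)\le C\alpha^{-1/2}.$$

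No convexity, unimodality or pointwise positivity of $W$ is assumed.

**Theorem 2 (delocalization).** Suppose that for some $\eta>0$
$$\int\frac{d\mu}{\omega^{1+\eta}(\omega+|k|^2)}<\infty.\tag{D}$$
Then for all sufficiently small $\alpha$ and every continuous potential $w$ that is bounded below,
$$\inf\operatorname{spec}(H+w)\ge E(0)+\inf\operatorname{spec}(-\tfrac14\Delta+w).$$
In particular $E(\kappa)-E(0)\ge\frac d2\sqrt\kappa$ and $\ell=\infty$. Moreover $t/144\le\underline s(t)\le\overline s(t)\le dt$ for all $t$.

The next bound is of Mermin–Wagner type and is not new in substance (compare [7, 20]). It shows that Theorem 1 is sharp.

**Proposition 3.** Assume $\mathsf K[M]<\infty$, and put $\mathcal E(p)=\frac1d\int\frac{|k|^2}{\omega}\frac{p^2}{p^2+\omega^2}d\mu$. For every $\alpha$, both $\ell^2$ and $\liminf_{t\to\infty}\underline s(t)$ are at least
$$\frac d\pi\int_0^\infty\frac{dp}{p^2+2\alpha\mathcal E(p)}\ \ge\ c\,\alpha^{-1/2}.$$

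**Corollary 4 (sharp criterion).** Assume $\mathsf K[M]<\infty$. Assume that, for some $R<\infty$, both $\mathsf K_R$ and $\mathsf K_\infty$ are comparable near $0$ to one regularly varying function, and that (N) holds if $d=1$. If (L) holds, the polaron is localized for all large $\alpha$, with $\ell^2\asymp\alpha^{-1/2}$. If (L) fails, then $\ell=\infty$ and $\underline s(t)\to\infty$ for every $\alpha$.

**Corollary 5 (phase transitions).**

(a) Let $W(x,t)=V(x)(1+|t|)^{-\xi}$ with $\xi>1$ and $V(x)=\int e^{ik\cdot x}\hat V(k)dk$. Assume $\hat V\ge0$ is radial, bounded and nonzero, with $\int|k|^2\hat V<\infty$. Localization occurs at large $\alpha$ if and only if $\xi<2$. If $d\ge2$ or $\xi>3/2$, the model is delocalized and diffusive at small $\alpha$.

(b) Let $\omega(k)=|k|^\nu$ and $|v(k)|^2=|k|^{\beta-d}1_{|k|\le1}$, with $\beta>\nu>0$. Localization occurs at large $\alpha$ if and only if $\beta<2\nu-2$. If $\beta>\nu+2$, the model is delocalized and diffusive at small $\alpha$.

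Thus (a) has a phase transition for $d\ge2$ and all $1<\xi<2$, and (b) has one for $\nu+2<\beta<2\nu-2$. I do not prove that the transition point is unique. The path statements concern the infinite-volume limit, rather than the end-to-end quantity $\mathbb E_T|x_T|^2$ of [3].

### 1.4 Method

Infrared bounds [8, 9] prove continuous symmetry breaking for compact spins by means of a sum rule. For translations of $\mathbb R^d$ that argument is empty, because the particle can spread over infinite volume. We instead add the soft modes scale by scale and close the following loop.

1. If the particle has mean square radius $\varepsilon$, then adding slower modes costs little energy.
2. This energy bound gives a large deviation estimate of chessboard type. On every time scale, the mean oscillation of the path is $O(\sqrt\varepsilon)$, apart from rare defects.
3. A John–Nirenberg argument turns this into a fourth moment bound $O(\varepsilon^2)$, uniformly in the number of scales.
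4. An infrared bound, whose nonlinear errors are orthogonal across scales, improves the mean square radius to $O(\alpha^{-1/2}+\varepsilon^2)$.

Theorem 2 combines the Lieb–Yamazaki commutator [15] with a scale-by-scale construction in the spirit of Pizzo [17]. The quantity carried through the induction is a dressed momentum operator.

## 2. Feynman–Kac bounds

We recall the operator-valued Feynman–Kac formula [12, 16]. For a continuous path $x$ on $[0,L]$, the time-ordered exponential of $-\int_0^Lh_S(x_s)ds$ is
$$U_S[x]=e^{u}\,e^{a^*(f)}e^{-L\,d\Gamma(\omega)}e^{a(g)},\tag{2.1}$$
where
$$f=\sqrt\alpha\int_0^Le^{-\omega s-ik\cdot x_s}ds,\qquad g=\sqrt\alpha\int_0^Le^{-\omega(L-s)-ik\cdot x_s}ds,$$
$$u=\alpha\iint_{s<t}\int_Se^{ik\cdot(x_t-x_s)-\omega(t-s)}d\mu\,ds\,dt-\alpha L\int_S\frac{d\mu}\omega .$$
The operator $U_S[x]$ is a contraction, and it preserves positivity in the Schrödinger representation of $\mathcal F_S$. It is multiplicative under concatenation of paths and factorizes over disjoint sets of modes. Reversing the path gives the adjoint.

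Fix $M'\subset M$ and $\kappa\ge0$. Let $\mathsf H=-\frac12\Delta+\kappa|x|^2+h_{M'}(x)$, $\mathsf E=\inf\operatorname{spec}\mathsf H$, and $A=\mathsf H-\mathsf E$. For a functional $G\ge0$ of paths on $[0,L]$, define
$$(\hat G\Phi)(z)=e^{L\mathsf E}\,\mathbb W_z\Big[G(x)\,e^{-\kappa\int_0^L|x_s|^2ds}\,U_{M'}[x]\,\Phi(x_L)\Big],\qquad\|G\|_*=\|\hat G\|\in[0,\infty].$$
The Feynman–Kac formula says that $\hat1=e^{-LA}$. The quantity $\|G\|_*$ is monotone and subadditive in $G$, and satisfies Fatou's lemma. By the standard Perron–Frobenius argument, for every Gaussian function $\chi$,
$$\langle\chi\otimes\Omega,e^{-TA}\chi\otimes\Omega\rangle=e^{-o(T)}.\tag{2.2}$$
We write $\bar x=L^{-1}\int_0^Lx_s\,ds$.

**Lemma 6.** Let $\lambda\in\mathbb R^d$.

(i) $\|e^{\lambda\cdot(x_L-x_0)}\|_*\le e^{L|\lambda|^2/2}$.

(ii) If $\kappa>0$, then $\|e^{\lambda\cdot\bar x}\|_*\le e^{|\lambda|^2/(4\kappa L)}$.

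(iii) Let $S\subset M'$ satisfy $0<\inf_S\omega\le\sup_S\omega\le1/L$. Let $\mathsf E'$ be defined like $\mathsf E$, with $M'\setminus S$ in place of $M'$. Then
$$\Big\|\exp\Big(\frac{\alpha}{e^2L}\iint_{[0,L]^2}\int_S\frac{1-\cos k\cdot(x_t-x_s)}{\omega}\,d\mu\,ds\,dt\Big)\Big\|_*\le e^{L(\mathsf E-\mathsf E')}.$$

*Proof.* (i) For bounded smooth $\varphi(x)$ with $|\nabla\varphi|\le|\lambda|$,
$$\operatorname{Re}\,e^{-\varphi}Ae^{\varphi}=A-\tfrac12|\nabla\varphi|^2\ge-\tfrac12|\lambda|^2 .$$
Hence $\|e^{-\varphi}e^{-LA}e^\varphi\|\le e^{L|\lambda|^2/2}$; this is Davies' method. Let $\varphi(x)\to\lambda\cdot x$.

(ii) The weight adds $-\lambda\cdot x/L$ to the potential. By completing the square and using translation invariance, this lowers the spectrum by exactly $|\lambda|^2/(4\kappa L^2)$.

(iii) View $\Phi$ as an $\mathcal F_S$-valued function of $z$ and the remaining field variables. Let $\Phi^\flat$ be its pointwise norm. Since $U_{M'\setminus S}[x]$ preserves positivity,
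$$(U_{M'}[x]\Phi)^\flat\le\|U_S[x]\|\,U_{M'\setminus S}[x]\Phi^\flat .$$
So the functional $G=\|U_S[x]\|^{-1}$ has $\|G\|_*\le e^{L(\mathsf E-\mathsf E')}$. It remains to compute $\|U_S[x]\|$.

Let $\tilde x$ be $x$ followed by its reversal. Then $U_S[x]U_S[x]^*=U_S[\tilde x]$, and $f=g$ in formula (2.1) for $\tilde x$. Put $y=(1-e^{-2L\omega})^{-1}f$. With the unitary Weyl operator $\mathcal W=e^{a^*(y)-a(y)}$,
$$e^{a^*(f)}e^{-2L\,d\Gamma(\omega)}e^{a(f)}=e^{\langle f,y\rangle}\,\mathcal We^{-2L\,d\Gamma(\omega)}\mathcal W^* .$$
Thus $2\log\|U_S[x]\|=u+\langle g,y\rangle$. Extend $\tilde x$ periodically and expand the geometric series in $y$. This gives
$$-2\log\|U_S[x]\|=\alpha\int_0^{2L}\!ds\int_0^\infty\! dt\int_Se^{-\omega t}\big(1-\cos k\cdot(\tilde x_{s+t}-\tilde x_s)\big)d\mu .$$
Reduce $t$ modulo $2L$, and use $e^{-\omega t}/(1-e^{-2L\omega})\ge e^{-2}/(2L\omega)$ for $t\le2L$. Each pair of times in $[0,L]^2$ occurs four times, and the claim follows. ∎

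**Ground state process.** Suppose $\kappa>0$ and $\inf_{M'}\omega>0$. Then $\mathsf H$ has a normalized ground state $\Psi$, which can be taken nonnegative.

This is standard (see [5]), and the usual discretization works for general $\mu$. Replace $\omega$ by a countably valued function, and project $e^{-ik\cdot x}$ onto a finite-dimensional invariant subspace, accurately for $x$ in a large ball. This approximates $\mathsf H$ in the norm resolvent sense by an operator with compact resolvent plus a decoupled massive field. So the spectrum below $\mathsf E+\inf\omega$ is discrete.

The formula $\mathbb EG=\langle\Psi,\hat G\Psi\rangle$ defines a stationary continuous process, with
$$\mathbb EG\le\|G\|_*,\qquad\mathbb E[x^i_0x^i_t]=\langle x^i\Psi,e^{-tA}x^i\Psi\rangle.\tag{2.3}$$

**Infinite-volume limits.** Now take $\mathsf H=H$. Let $\mathbb Q_T$ be the law of $(x_{u+t}-x_u)_{t\ge0}$, where $u$ is uniform on $[0,T]$ and $x\sim\mathbb P_T$ is frozen after time $T$.

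**Lemma 7.** For bounded $G\ge0$ depending only on the increments in $[0,L]$, we have $\limsup_T\mathbb Q_TG\le\|G\|_*$. The laws $\mathbb Q_T$ are tight as $T\to\infty$. Every limit point $\mathbb Q$ has stationary increments and satisfies $\mathbb QG\le\|G\|_*$ for all continuous functionals $G\ge0$ of the increments in $[0,L]$. Finally,
$$\overline s(t)\le\sup_{\mathbb Q}\mathbb Q|x_t|^2\le dt .$$

*Proof.* Let $G\ge0$ be a functional of the increments, let $G_u$ be its translate to $[u,u+L]$, and let $\lambda>0$. For $0\le u<L$, put $F=\prod_i(1+\lambda G_{u+iL})$, the product running over the blocks inside $[0,T]$. By the Markov property, $\|F\|_*\le(1+\lambda\|G\|_*)^{T/L}$.

Put $Z_T=e^{TE(0)}\mathbb W_0\langle\Omega,U_M[x]\Omega\rangle$. Testing $\hat F$ on $\chi\otimes\Omega$, with normalized Gaussians $\chi$ of increasing width, gives $Z_T\,\mathbb E_TF\le\|F\|_*$. Also $Z_T\ge e^{-o(T)}$ by (2.2). Jensen's inequality and integration over $u$ now yield
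$$\limsup_{T\to\infty}\frac1T\int_0^{T-L}\mathbb E_T\log(1+\lambda G_u)\,du\le\lambda\|G\|_*.\tag{2.4}$$
For bounded $G$, divide by $\lambda$ and let $\lambda\downarrow0$ to get the first claim.

Since $U_M$ is a contraction, $\|G\|_*\le e^{LE(0)}\mathbb W_0G$. This gives tightness. Stationarity of the increments is clear, and the bound for limit points follows by truncation.

Averaging Lemma 6(i) over a Gaussian vector shows that $G=e^{|x_t-x_0|^2/4t}$ has $\|G\|_*\le2^{d/2}$. Moreover
$$\log(1+\lambda G)\ge\big(|x_t-x_0|^2/4t-\log\lambda^{-1}\big)_+ .$$
So (2.4) gives the uniform integrability needed for $\overline s(t)\le\sup_{\mathbb Q}\mathbb Q|x_t|^2$. The last inequality follows from Lemma 6(i). ∎

## 3. A John–Nirenberg lemma with rare defects

For a real continuous process $X$ and an interval $I$, let
$$O_I=\frac1{|I|^2}\iint_{I^2}\min(|X_t-X_s|^2,1)\,ds\,dt .$$

**Lemma 8.** Let $L_j=2^jL_0$ for $0\le j\le J$, and let $0<L_0\le\varepsilon\le1/(16C_0)$. Assume the following for intervals $I\subset[0,L_J]$.

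(a) $\|\operatorname{osc}_IX\|_8\le C_0|I|^{1/2}$.

(b) $\mathbb P(O_I>C_0\varepsilon)\le e^{-a_j}$ whenever $|I|=L_j$, where $a_j>0$ and $\sum_j1/a_j\le1/10$.

Then, with $\bar X$ the average over $[0,L_J]$ and $C$ depending only on $C_0$,
$$\frac1{L_J}\int_0^{L_J}\mathbb E|X_s-\bar X|^4ds\le C\varepsilon^2 .$$

*Proof.* Let $c_I$ be the lower median of $X$ on $I$ with respect to Lebesgue measure. Put $b=(16C_0\varepsilon)^{1/2}\le1$. Call $I$ *good* if $O_I\le C_0\varepsilon$, and *bad* otherwise.

If $|X_s-c_I|>b$, then $|X_t-X_s|>b$ for at least half of the $t\in I$. Hence for good $I$,
$$|\{s\in I:|X_s-c_I|>b\}|\le|I|/8,\qquad |c_{I'}-c_I|\le b\ \text{ for each half }I'\text{ of }I.\tag{3.1}$$
The second statement follows from the first.

*Step 1: one scale.* Let $|I|=L_j$, let $I'$ be a half of $I$, and put $Y=|c_I-c_{I'}|$. We claim that $\|Y\|_6\le Cb$.

For $0\le i\le j$, cover $I$ by $2^{i+1}-1$ intervals of length $L_{j-i}$, with consecutive ones sharing a half. If all of them are good, consecutive medians differ by at most $2b$. The median of a disjoint union lies between the extreme medians of its parts. So in this case $Y\le2^{i+2}b$; for $i=0$ use (3.1) directly.

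Therefore $Y>2^{i+2}b$ forces a bad interval at each of the levels $j,\dots,j-i$. By (b), one of $a_j,\dots,a_{j-i}$ is at least $10(i+1)$. Hence
$$\mathbb P(Y>2^{i+2}b)\le q^{i+1},\qquad q=2e^{-10}.$$
On the event $Y>2^{j+2}b$, use $\|Y\|_8\le C2^{j/2}b$, from (a), and Hölder's inequality. This gives
$$\mathbb EY^6\le Cb^6\Big(1+\sum_i2^{6i}q^i+2^{3j}q^{j/4}\Big)\le Cb^6,$$
because $8q^{1/4}<1$.

*Step 2: a run of good scales.* This is the stopping argument of John and Nirenberg, in the median form of John and Strömberg [21]. Let $I$ be a dyadic subinterval of $[0,L_J]$. Call a dyadic $I'\subset I$ with $|I'|\ge L_0$ *reachable* if every dyadic $I''$ with $I'\subsetneq I''\subset I$ is good. For $s\in I$, let $D_I(s)$ be the maximum of $|c_{I'}-c_I|$ over reachable $I'\ni s$.

Consider the maximal reachable intervals $I'$ with $|c_{I'}-c_I|>b$. If there are any, then $I$ is good. On at least half of each such $I'$ we have $|X-c_I|>b$, so their total length is at most $|I|/4$. Each has a good parent, so maximality and (3.1) give $|c_{I'}-c_I|\le2b$. Iterating inside these intervals, we obtain for every path
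$$|\{s\in I:D_I(s)>2lb\}|\le4^{-l}|I|\qquad(l=0,1,\dots).\tag{3.2}$$

*Step 3: all scales.* Choose $s$ uniformly in $[0,L_J]$, independently of $X$. Let $I_j\ni s$ be the dyadic interval of length $L_j$. Cutting the chain $I_J\supset\dots\supset I_0$ at its bad members gives
$$|X_s-c_{I_J}|\le\operatorname{osc}_{I_0}X+D_{I_J}(s)+\sum_{j=1}^J1_{\{I_j\text{ bad}\}}\big(|c_{I_j}-c_{I_{j-1}}|+D_{I_{j-1}}(s)\big).$$
By (a), Step 1, (3.2) and Hölder's inequality,
$$\|X_s-c_{I_J}\|_4\le Cb\Big(1+\sum_je^{-a_j/12}\Big)\le Cb\Big(1+12\sum_j\frac1{a_j}\Big)\le Cb .$$
Finally, $\|X_s-\bar X\|_4\le2\|X_s-c_{I_J}\|_4$. ∎

## 4. An infrared bound

Let $\Psi$ be the ground state of $\mathsf H$ from Section 2. With $d\zeta$ the uniform probability measure on the unit sphere, put
$$F_r(x)=\frac dr\int\zeta_1\sin(r\zeta\cdot x)\,d\zeta\quad(r>0),\qquad F_0(x)=x^1 .$$
This is continuous at $r=0$. Since $|y\cos y-\sin y|\le y^2/2$,
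$$|\partial_rF_r(x)|\le\tfrac d2|x|^2.\tag{4.1}$$

**Lemma 9.** Let $S\subset M'$ have $\mathsf K[S]>0$, with $|k|\le R$ and $\omega\le1/L$ on $S$. Let $\mathsf P=1(1/L<A\le2/L)$. Then
$$\|\mathsf P\,x^1\Psi\|\le\frac{3}{\sqrt{\alpha\mathsf K[S]L}}+3\int_0^R\|\mathsf P\,\partial_rF_r(x)\Psi\|\,dr .$$

*Proof.* Take $h=-ik_1\omega^{-1}1_S$. The field is massive, so $\Psi$ lies in the domain of the number operator, and the following commutator computations are justified. We have
$$[\mathsf H,a^*(h)]=a^*(\omega h)-\sqrt\alpha\,\langle e^{-ik\cdot x},h\rangle .$$
Therefore
$$\|A^{1/2}a(h)\Psi\|^2+\|A^{1/2}a^*(h)\Psi\|^2=\langle\Psi,[a(h),[\mathsf H,a^*(h)]]\Psi\rangle=\langle h,\omega h\rangle=\mathsf K[S].\tag{4.2}$$
The pull-through formula reads $a(k,\omega)\Psi=\sqrt\alpha\,(A+\omega)^{-1}e^{-ik\cdot x}\Psi$. By $O(d)$-invariance it gives
$$a(h)\Psi=\sqrt\alpha\,\mathsf K[S]\,\Xi,\qquad\Xi=\int(A+\omega)^{-1}F_{|k|}(x)\Psi\,d\varrho,$$
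where $d\varrho=(d\,\mathsf K[S])^{-1}|k|^2\omega^{-1}1_S\,d\mu$ is a probability measure. By (4.2), $\|\mathsf P\Xi\|\le(L/(\alpha\mathsf K[S]))^{1/2}$.

Now write $F_{|k|}=x^1+\int_0^{|k|}\partial_rF_r\,dr$. On the range of $\mathsf P$ we have $L/3\le(A+\omega)^{-1}\le L$. Hence
$$\|\mathsf P\Xi\|\ge\frac L3\|\mathsf Px^1\Psi\|-L\int_0^R\|\mathsf P\,\partial_rF_r\Psi\|\,dr .\qquad∎$$

## 5. Proof of Theorem 1

Write $\mathsf K(\sigma)=\mathsf K_R(\sigma)$ and $\delta=\alpha^{-1/2}\le1$. In this section, constants $C$ depend only on $\mu$, $d$ and $R$.

### 5.1 Scales

Replace $(M,\mu)$ by $(M\times[0,1],\mu\otimes du)$. This only adds uncoupled modes, so it changes neither $E(\kappa)$ nor $W$. It allows us to split each shell in any proportion.

Order $\bigcup_j\Sigma_j\times[0,1]$ lexicographically by $(j,u)$. Cut it into consecutive pieces $S_0,S_1,\dots$ such that
$$\alpha\mathsf K[S_n]=\kappa_{n+1},\qquad\text{where }\ \kappa_n=2^{-n}\alpha\mathsf K(1).$$
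By (L), $\mathsf K(\sigma)>0$ for all $\sigma>0$, so each piece meets only finitely many shells. Inequality (N) holds with $S_n$ in place of $\Sigma_j$.

If $\Sigma_j$ is the first shell met by $S_n$, put $\omega_n=2^{-j}$. Then $\omega\le\omega_n$ on $S_n$, and $\mathsf K(\omega_n/2)\le2^{-n}\mathsf K(1)$. Hence
$$\sum_n2^{n-1}\omega_n=\int_0^1\sum_{n:\,\sigma\le\omega_n/2}2^n\,d\sigma\le\int_0^1\frac{2\mathsf K(1)}{\mathsf K(\sigma)}d\sigma<\infty.\tag{5.1}$$

For $j\ge0$ define
$$L_j=2^j\delta,\qquad m(j)=\min\{m:\omega_mL_j\le1\},\qquad N_j=\kappa_{m(j)}L_j .$$
If $m(j)=m\ge1$, then $L_j>1/\omega_{m-1}$. Grouping the terms by $m(j)$ and using (5.1),
$$\sum_j\frac1{N_j}\le\frac2{\kappa_0\delta}+\sum_{m\ge1}\frac{2\omega_{m-1}}{\kappa_m}\le C\delta.\tag{5.2}$$

Fix $\tau>0$. Let $M_n$ consist of $S_0,\dots,S_{n-1}$, together with all modes outside $\bigcup_mS_m$ that have $\omega\ge\tau$. Let $E_n(\kappa)$ be the bottom of the spectrum of $-\frac12\Delta+\kappa|x|^2+h_{M_n}(x)$. Using $h_S\ge0$, and the vacuum as a trial state for the omitted modes,
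$$0\le E(\kappa)-E_n(\kappa)\le\alpha\int_{M\setminus M_n}\frac{d\mu}\omega\longrightarrow0\qquad(n\to\infty,\ \tau\to0).\tag{5.3}$$

In the coherent state $a=\sqrt\alpha/\omega$, the expectation of $h_{S_n}(x)$ is
$$\alpha\int_{S_n}\frac{|1-e^{-ik\cdot x}|^2}{\omega}\,d\mu\le\kappa_{n+1}|x|^2 .$$
So $E_{n+1}(\kappa_{n+1})\le E_n(\kappa_n)$. Consequently
$$E_n(\kappa)\le E_m(\kappa_m)\qquad(m\le n,\ 0\le\kappa\le\kappa_n).\tag{5.4}$$

### 5.2 The induction

**Claim.** There is a constant $\Theta\ge1$ such that, with $\varepsilon=\Theta\delta$, for all large $\alpha$ and all $n$ and $\tau$,
$$E_n(\kappa_n)-E_n(0)\le\varepsilon\kappa_n.\tag{5.5}$$

For $0<\theta\le1$, consider the ground state $\Psi$ and its process, for the modes $M_n$ and the trap $\kappa=\theta\kappa_n$. Write $v(\theta)=\mathbb E|x_0|^2$. The function $E_n$ is concave and continuous on $[0,\infty)$, and $v(\theta)$ is a supergradient at $\theta\kappa_n$. So (5.5) says that
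$$\int_0^1v(\theta)\,d\theta\le\varepsilon .$$

By (2.3), the function $D(t)=\mathbb E|x_t-x_0|^2$ is increasing and concave. Lemma 6 gives $D(t)\le dt$ and $\mathbb E|\bar x|^2\le d/(2\kappa L)$. Thus for every $L>0$,
$$v(\theta)\le2D(L)+\frac d{\kappa L}.\tag{5.6}$$

For $n=0$, take $L=\kappa^{-1/2}$. This gives $v(\theta)\le C\delta\theta^{-1/2}$, which proves (5.5) if $\Theta$ is large.

Now let $n\ge1$, and assume (5.5) for all smaller indices. Let $J$ be the largest $j$ with $\omega_{n-1}L_j\le1$. By (5.1),
$$\frac1{\kappa L_J}\le\frac{2\omega_{n-1}}{\theta\kappa_n}\le\frac{C\delta}\theta.\tag{5.7}$$

*Oscillation bound.* Let $j\le J$ and $m=m(j)$, so that $m\le n-1$. Apply Lemma 6(iii) with $S=S_m$ and $L=L_j$. Here $\mathsf E'\ge E_m(0)$. By (5.4) and the induction hypothesis, $\mathsf E-\mathsf E'\le\varepsilon\kappa_m$. Using (N), we obtain for each coordinate of the path
$$\|e^{c_1N_jO_I}\|_*\le e^{\varepsilon N_j}\qquad\big(|I|=L_j,\ c_1=c_0/(2e^2)\big).\tag{5.8}$$
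So $\mathbb P(O_I>2\varepsilon/c_1)\le e^{-\varepsilon N_j}$.

By (5.2), hypothesis (b) of Lemma 8 holds with $a_j=\varepsilon N_j$, provided $\Theta$ is large. Hypothesis (a) follows from Lemma 6(i) and Kolmogorov's continuity estimate. The requirement $\varepsilon\le1/(16C_0)$ holds for large $\alpha$. Therefore, with $\bar x$ the average over $[0,L_J]$,
$$\frac1{L_J}\int_0^{L_J}\mathbb E|x_s-\bar x|^4ds\le C\varepsilon^2.\tag{5.9}$$

*A crude bound, for small $\theta$.* A quarter of the pairs in $[0,L_J]^2$ have $|t-s|\ge L_J/2$. So (5.9) gives $D(L_J/2)\le C\varepsilon$. By concavity, $D(L)\le C\varepsilon L/L_J$ for $L\ge L_J$. Take $L=L_J\theta^{-1/2}$ in (5.6), and use (5.7):
$$v(\theta)\le C\varepsilon\,\theta^{-1/2}.\tag{5.10}$$

*An improved bound.* By stationarity, (5.9), Lemma 6(ii) and (5.7),
$$\big\||x|^2\Psi\big\|=(\mathbb E|x_0|^4)^{1/2}\le C\varepsilon+\frac C{\kappa L_J}\le\frac{C\varepsilon}\theta.\tag{5.11}$$
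We split $x^1\Psi$ according to the spectrum of $A$. For the two extreme ranges, (2.3) and Lemma 6 give
$$\|1(A>2/L_0)\,x^1\Psi\|^2\le\mathbb E(x^1_{L_0}-x^1_0)^2\le\delta,\qquad
\|1(A\le1/L_J)\,x^1\Psi\|^2\le e\,\mathbb E(\bar x^1)^2\le\frac{C\delta}\theta .$$
The remaining range is covered by the mutually orthogonal projections $\mathsf P_j=1(1/L_j<A\le2/L_j)$, $0\le j\le J$. Apply Lemma 9 with $S=S_{m(j)}$, for which $\alpha\mathsf K[S]L_j=N_j/2$. Minkowski's inequality and orthogonality give
$$\Big(\sum_j\|\mathsf P_jx^1\Psi\|^2\Big)^{1/2}\le3\Big(\sum_j\frac2{N_j}\Big)^{1/2}+3\int_0^R\|\partial_rF_r\Psi\|\,dr\le C\sqrt\delta+\frac{C\varepsilon}\theta .$$
The last step uses (5.2), (4.1) and (5.11). The other coordinates are treated identically, so
$$v(\theta)\le\frac{C\delta}\theta+\frac{C\varepsilon^2}{\theta^2}.\tag{5.12}$$

*Closing the induction.* Use (5.10) for $\theta\le\theta_0$ and (5.12) for $\theta>\theta_0$:
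$$\int_0^1v(\theta)\,d\theta\le\varepsilon\Big(C\sqrt{\theta_0}+\frac C{\Theta\theta_0}+\frac{C\Theta\delta}{\theta_0^2}\Big).$$
The constant $C$ does not depend on $\Theta$, $\alpha$, $n$ or $\tau$. Choose $\theta_0$ small, then $\Theta$ large, then $\alpha$ large, so that each term in the bracket is at most $1/3$. This proves the Claim.

### 5.3 Conclusion

By concavity and (5.5), $E_n(\kappa)-E_n(0)\le\varepsilon\kappa$ for all $\kappa\ge\kappa_n$. By (5.3), $E(\kappa)-E(0)\le\varepsilon\kappa$ for every $\kappa>0$. Hence $\ell^2\le\Theta\alpha^{-1/2}$.

For the path statement, apply Lemma 6(iii) to $H$ itself, with $S=S_m$. By (5.3)–(5.5), as $\tau\to0$,
$$E(0)\le E_m(0)+\varepsilon\kappa_m+o(1)\le\mathsf E'+\varepsilon\kappa_m+o(1).$$
So (5.8) holds for $H$ and every $j$. By Lemmas 6(i), 7 and 8, every limit point $\mathbb Q$ satisfies (5.9) for all $J$. Choose $L_J\ge2t$. Since the increments are stationary,
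$$\mathbb Q|x_t|^2=\frac2{L_J}\int_0^{L_J/2}\mathbb Q|x_{s+t}-x_s|^2ds\le C\varepsilon .$$
Lemma 7 gives $\overline s(t)\le C\varepsilon$. ∎

## 6. Proof of Theorem 2

We reuse the index $n$ for new cutoffs: $M_0=\emptyset$, and $M_n=\{\omega>2^{-n}\}$ for $n\ge1$. In the frame moving with the particle, the Hamiltonian with modes $M_n$ is the direct integral, over the total momentum $P$, of
$$H_n(P)=\tfrac12|P-P_f|^2+h_{M_n}(0),\qquad P_f=d\Gamma(k).$$
Let $E_n=\inf\operatorname{spec}H_n(0)$ and $A_n(P)=H_n(P)-E_n$. Gross's inequality [11] states that $A_n(P)\ge0$ for all $P$. It follows from $|e^{-tH_n(P)}\Phi|\le e^{-tH_n(0)}|\Phi|$ in the Schrödinger representation. As in (5.3), $E_n\uparrow E(0)$.

All inequalities below hold on the form domain, which does not depend on $P$.

**Lemma 10.** Assume (D), and let $\alpha$ be small. For each $n$ there exist:

- a normalized ground state $\psi_n$ of $H_n(0)$, with projection $\pi_n$;
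- a $d$-tuple $\Pi_n$ of self-adjoint operators, with $\Pi_n-P_f$ bounded and $\Pi_n\psi_n=0$;
- a number $\Lambda_n\in[2,4]$,

such that for all $P$ and $\Phi$,
$$\|(P-\Pi_n)\Phi\|^2+2^{-n}\|\pi_n^\perp\Phi\|^2\le\Lambda_n\langle\Phi,A_n(P)\Phi\rangle.\tag{6.1}$$

*Proof.* For $n=0$, take $\Pi_0=0$ and $\Lambda_0=2$.

Assume the statement for $n$. Put $S=M_{n+1}\setminus M_n$ and $\sigma=2^{-n-1}$. By (D), there is a constant $C_\mu>0$ such that
$$b:=\int_S\frac{d\mu}{\sigma(\sigma+|k|^2)}\qquad\text{satisfies}\qquad 8\sqrt{\alpha b}\le\varepsilon:=C_\mu\sqrt\alpha\,2^{-\eta n/2}.$$
In the rest of the proof, $C$ depends only on $d$.

Let $N'$, $H'$ and $P'$ be the number, free energy and momentum operators on $\mathcal F_S$. Put
$$\tilde A(P)=A_n(P-P')+H',\qquad\tilde\Pi=\Pi_n+P',$$
and let $\tilde\pi$ project onto $\psi_n\otimes\Omega$. Apply (6.1) at each fixed value of $P'$, and use $H'\ge\sigma N'$. This gives
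$$\|(P-\tilde\Pi)\Phi\|^2+\sigma\|\tilde\pi^\perp\Phi\|^2\le\Lambda_n\langle\Phi,\tilde A(P)\Phi\rangle.\tag{6.2}$$

*Step 1: the new interaction is small.* Let $B=-\sqrt\alpha\,(a(1_S)+a^*(1_S))$ and $g=1_S/(\sigma+|k|^2)$. Then
$$a(1_S)=\sigma a(g)+\sum_i[P_i-\tilde\Pi_i,\,a(k_ig)],\qquad\sigma\|g\|^2+\sum_i\|k_ig\|^2=\sigma b .$$
By Cauchy–Schwarz,
$$|\langle\Phi,a(1_S)\Phi\rangle|\le\sqrt{\sigma b}\;\|(N'+1)^{1/2}\Phi\|\,\big(\sigma\|\Phi\|^2+4\|(P-\tilde\Pi)\Phi\|^2\big)^{1/2}.$$
Together with (6.2) and $\sigma N'\le\tilde A(P)$, this gives
$$\pm B\le\varepsilon\,(\tilde A(P)+\sigma).\tag{6.3}$$

Since $B$ has zero expectation in $\psi_n\otimes\Omega$, it follows that $A_{n+1}(P)=\tilde A(P)+B+\gamma$ for some $\gamma\in[0,\varepsilon\sigma]$. In particular,
$$(1-\varepsilon)\tilde A(P)\le A_{n+1}(P)+\varepsilon\sigma.\tag{6.4}$$

By (6.2), $\tilde A(0)$ has a spectral gap of at least $\sigma/4$. By (6.3) and the min–max principle, $H_{n+1}(0)$ has a simple ground state $\psi$. Call its projection $\pi$. The symmetry $k\mapsto-k$ gives $\langle\psi,P_f\psi\rangle=0$. By (6.2) and (6.4),
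$$\|\tilde\Pi\psi\|^2+\sigma\|\tilde\pi^\perp\psi\|^2\le C\varepsilon\sigma .$$

Define $\Pi=\pi^\perp\tilde\Pi\pi^\perp$. Then $\|\Pi-\tilde\Pi\|+\sqrt\sigma\,\|\pi-\tilde\pi\|\le C\sqrt{\varepsilon\sigma}$. For $\Phi=z\psi+\Phi^\perp$ with $\Phi^\perp\perp\psi$, put
$$\mathsf l_P(\Phi)^2=\|(P-\Pi)\Phi\|^2+\sigma\|\Phi^\perp\|^2=|z|^2|P|^2+\|(P-\Pi)\Phi^\perp\|^2+\sigma\|\Phi^\perp\|^2,$$
$$\mathsf r_P(\Phi)^2=\langle\Phi,A_{n+1}(P)\Phi\rangle .$$
From (6.2) and (6.4),
$$\mathsf l_P(\Phi)\le(1+\varepsilon)\sqrt{\Lambda_n}\;\mathsf r_P(\Phi)+C\sqrt{\varepsilon\sigma}\,\|\Phi\|.\tag{6.5}$$

*Step 2: removing the last term.* Put $\theta=\varepsilon^{1/4}$. If $|P|\ge\theta\sqrt\sigma$, then $\mathsf l_P(\Phi)\ge\theta\sqrt\sigma\|\Phi\|$. So (6.5) gives
$$\mathsf l_P(\Phi)^2\le(1+C\theta)\Lambda_n\,\mathsf r_P(\Phi)^2.\tag{6.6}$$

For smaller $P$, write $P=\lambda P^*$ with $|P^*|=\theta\sqrt\sigma$ and $0\le\lambda<1$. Put $\Phi^*=\lambda z\psi+\Phi^\perp$, and abbreviate $\mathsf l=\mathsf l_P(\Phi)$ and $\mathsf r=\mathsf r_P(\Phi)$. Since $|P^*-P|\,\|\Phi^\perp\|\le\theta\mathsf l$,
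$$\mathsf l_{P^*}(\Phi^*)\ge(1-\theta)\,\mathsf l .$$
Next,
$$\mathsf r^2=\tfrac12|z|^2|P|^2-2\operatorname{Re}\,\bar zP\cdot\langle P_f\psi,\Phi^\perp\rangle+\mathsf r_P(\Phi^\perp)^2 .$$
The first two terms do not change when $(P,z)$ is replaced by $(P^*,\lambda z)$. The third is a nonnegative quadratic polynomial in $P$ with leading term $\frac12|P|^2\|\Phi^\perp\|^2$. Its square root is therefore $\|\Phi^\perp\|$-Lipschitz in $P$. Also $\mathsf r_P(\Phi^\perp)\le\mathsf r+\mathsf l$ by the triangle inequality. Hence
$$\mathsf r_{P^*}(\Phi^*)^2\le\mathsf r^2+2\theta\mathsf l(\mathsf r+\mathsf l)+\theta^2\mathsf l^2 .$$
Apply (6.6) to $(P^*,\Phi^*)$, and absorb the terms of order $\theta\mathsf l^2$ into the left side. This proves (6.6) for all $P$, with a larger $C$.

Thus (6.1) holds for $n+1$, with $\psi_{n+1}=\psi$, $\Pi_{n+1}=\Pi$ and $\Lambda_{n+1}=(1+C\varepsilon^{1/4})\Lambda_n$. The sum of $\varepsilon^{1/4}$ over all $n$ is $O(\alpha^{1/8})$. So $\Lambda_n$ stays below $4$ when $\alpha$ is small. ∎

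**The energy bound.** Work on the full Fock space. Put $\hat\Pi=\Pi_n+d\Gamma(k1_{M\setminus M_n})$ and $A(P)=H(P)-E(0)$. Since $h_{M\setminus M_n}\ge0$, Lemma 10 gives
$$A(P)\ge\tfrac14|P-\hat\Pi|^2-(E(0)-E_n).\tag{6.7}$$
In the moving frame, $P=-i\nabla_x$, and $\hat\Pi$ is symmetric and independent of $x$. So the diamagnetic inequality
$$\big|\nabla_x\|\Phi(x)\|\big|\le\|((P-\hat\Pi)\Phi)(x)\|$$
holds. It yields $\inf\operatorname{spec}(H+w)\ge E_n+\inf\operatorname{spec}(-\frac14\Delta+w)$. Let $n\to\infty$.

**The displacement bound.** Take $G=e^{-|x_t-x_0|^2/(2r^2)}$. In the fiber $P$, the operator $\hat G$ equals $\int e^{-tA(P+q)}\gamma_r(dq)$, where $\gamma_r$ is the centered Gaussian measure with covariance $r^{-2}$.

Choose $n$ with $t(E(0)-E_n)\le1$. By (6.7) and operator monotonicity of the inverse,
$$e^{-tA(P+q)}\le\frac2{2+tA(P+q)}\le\frac2{1+\frac t4(P_1+q_1-\hat\Pi_1)^2}.$$
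The density of $q_1$ is at most $r/\sqrt{2\pi}$, so $\|G\|_*\le\sqrt{8\pi}\,r/\sqrt t$. For $r=\sqrt t/12$ this is at most $1/2$. Since $|x_t-x_0|^2\ge2r^2(1-G)$, Lemma 7 gives $\underline s(t)\ge r^2=t/144$. The upper bound is also contained in Lemma 7. ∎

## 7. Sharpness and examples

**Proof of Proposition 3.** Consider the path measure associated with $\langle\chi\otimes\Omega,e^{-T(H+\kappa|x|^2)}\chi\otimes\Omega\rangle$. For $\phi\in C_c^\infty(0,T)$, let $\partial_\phi$ be the derivative along the shift $x^1\mapsto x^1+\lambda\phi$. Put
$$Y=\int\phi'\,dx^1+\partial_\phi\Big(\kappa\int_0^T|x_s|^2ds-\alpha\iint_{s<t}W(x_t-x_s,t-s)\,ds\,dt\Big).$$
Gaussian integration by parts gives $\mathbb E[FY]=\mathbb E[\partial_\phi F]$. Since $-\partial_1^2W(x,t)\le\int k_1^2e^{-\omega|t|}d\mu$,
$$\mathbb EY^2=\mathbb E\,\partial_\phi Y\le\mathcal A_\kappa(\phi):=\frac1{2\pi}\int\big(p^2+2\kappa+2\alpha\mathcal E(p)\big)|\hat\phi(p)|^2dp .$$

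Fix $\phi\in C_c^\infty(\mathbb R)$, and apply this to $\phi(\cdot-u)$ with $F=x_u^1$. Cauchy–Schwarz gives $\mathbb E|x_u|^2\ge d\,\phi(0)^2/\mathcal A_\kappa(\phi)$, for all $u$ outside a bounded neighborhood of the endpoints. Integrate over $u$ and $\kappa$, and use (2.2). This yields
$$\ell^2\ge d\,\phi(0)^2/\mathcal A_0(\phi).$$
The same argument under $\mathbb P_T$, with $F=x^1_u-x^1_{u+t}$, gives the same lower bound for $\underline s(t)$ whenever $\phi(t)=0$.

Finally, approximate in $H^1$ the function with $\hat\phi=(p^2+2\alpha\mathcal E+\lambda)^{-1}$, and let $\lambda\downarrow0$. This gives the stated integral. It is at least $c\alpha^{-1/2}$ because $\mathcal E\le\mathsf K[M]$. ∎

**Proof of Corollary 4.** If (L) holds, combine Theorem 1 and Proposition 3. Suppose that (L) fails. Integration by parts gives
$$\mathcal E(p)\le\mathsf K_\infty(p)+2p^2\int_p^\infty\mathsf K_\infty(\sigma)\,\sigma^{-3}d\sigma .$$
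If the index of regular variation is below $2$, Karamata's theorem [1] gives $p^2+\mathcal E(p)\le C\mathsf K_R(p)$ near $0$. If the index is at least $2$, then $p^2+\mathcal E(p)\le Cp$ near $0$. In both cases the integral in Proposition 3 diverges. ∎

**Proof of Corollary 5.** (a) Take $d\mu=\hat V(k)\,dk\;\Gamma(\xi)^{-1}\omega^{\xi-1}e^{-\omega}d\omega$. For large $R$ we have $\mathsf K_R(\sigma)\asymp\mathsf K_\infty(\sigma)\asymp\sigma^{\xi-1}$. So (L) is equivalent to $\xi<2$. Condition (N) follows from Taylor expansion and the Riemann–Lebesgue lemma.

As $\omega\to0$, the integral $\int\hat V(k)(\omega+|k|^2)^{-1}dk$ is $O(1)$ for $d\ge3$, $O(\log\frac1\omega)$ for $d=2$, and $O(\omega^{-1/2})$ for $d=1$. This gives (D) in the stated range.

(b) Take $R=1$. Then $\mathsf K_1(\sigma)=\mathsf K_\infty(\sigma)=c\,\sigma^{(\beta+2)/\nu-1}$ for $\sigma\le1$. So (L) is equivalent to $\beta<2\nu-2$. Condition (N) holds for $\Sigma_0$ as in (a), and for all $\Sigma_j$ by scaling. Condition (D) holds when $\beta>\nu+2$.

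In both cases, apply Corollary 4 and Theorems 1 and 2. ∎
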